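\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Anomalous dissipation for the quasi-geostrophic equation]{On the anomalous dissipation for the quasi-geostrophic equation with nonlocal L\'evy-type diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy balance of the forced active scalar equation with velocity $\nabla^\perp|D|^{\beta-2}\theta$, $0<\beta\le1$, and L\'evy-type diffusion. The case $\beta=1$ is the SQG equation. For the diffusion $|D|^\alpha$ and forces in $L^1_tL^2_x$, we prove that anomalous dissipation occurs if and only if $\alpha<\beta$. In every supercritical case, including the inviscid one and some logarithmically supercritical ones, we find a smooth datum and an arbitrarily small force whose unique vanishing viscosity solution loses all of its energy at a single time. This solution is bounded and has every H\"older regularity below the Onsager exponent $\beta/3$. At the critical order, and up to one logarithm below it, all vanishing viscosity solutions satisfy the energy equality.
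\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the nonlinear drift-diffusion equation
\begin{equation}\label{QG}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+\LL\theta=f,\qquad u=\nabla^\perp|D|^{\beta-2}\theta,&\quad\text{in }\T^2\times\R^+,\\
\theta(x,0)=\theta_0(x),&\quad\text{on }\T^2.
\end{cases}
\end{equation}
Here $\T^2=(\R/2\pi\Z)^2$, $|D|=(-\Delta)^{1/2}$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $0<\beta\le 1$, and the functions $\theta,\theta_0,f$ have zero spatial mean. For $\beta=1$ this is the surface quasi-geostrophic (SQG) equation. The excluded value $\beta=0$ gives the velocity law of the two-dimensional Euler equation. The diffusion is the L\'evy-type operator
\begin{equation}\label{L}
\LL\theta(x)=\mathrm{p.v.}\int_{\R^2}\big(\theta(x)-\theta(x+y)\big)K(y)\dd y,
\end{equation}
whose kernel satisfies
\[
K(y)=K(-y)\ge0,\qquad \int_{\R^2}\min\{1,|y|^2\}K(y)\dd y<\infty .
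\]
The inviscid case $K=0$ is allowed. The symbol of $\LL$ is
\[
A(\xi)=\int_{\R^2}\big(1-\cos(\xi\cdot y)\big)K(y)\dd y,
\]
and we write $\|g\|_A^2=\langle\LL g,g\rangle$. The model kernels $|y|^{-2-\alpha}\log^{-\mu}(e+|y|^{-1})$, with $0<\alpha<2$ and $\mu\ge0$, give
\begin{equation}\label{model}
A(\xi)\approx\frac{|\xi|^\alpha}{\log^\mu(e+|\xi|)},\qquad |\xi|\ge1 .
\end{equation}
The cases $\alpha>\beta$, $\alpha=\beta$ and $\alpha<\beta$ are called subcritical, critical and supercritical.

For the unforced critical equation, global regularity was proved in \cite{CV,KNV} when $\beta=1$ and in \cite{CIW} when $\beta<1$. For SQG it persists if $\alpha=1$ and $\mu\le1$ in \eqref{model}, see \cite{DKSV}. In the supercritical case, Constantin and Wu \cite{CW} showed that SQG solutions with a H\"older exponent above $1-\alpha$ are smooth. Silvestre \cite{Sil} obtained the corresponding differentiability theorem for the linear equation. Xue and Ye \cite{XY}, whose paper is our starting point, extended it to vanishing viscosity solutions and L\'evy-type operators. Below the exponent $1-\alpha$, solutions of the linear equation can become discontinuous \cite{SVZ}.

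We ask how badly a vanishing viscosity solution of the nonlinear equation can behave outside this differentiable regime. Smooth solutions satisfy the energy equality
\begin{equation}\label{EE}
\frac12\|\theta(t)\|_{L^2}^2+\int_0^t\|\theta\|_A^2\dd s=\frac12\|\theta_0\|_{L^2}^2+\int_0^t\langle f,\theta\rangle\dd s .
\end{equation}
For data $\theta_0\in L^2$ and forces $f\in L^1_tL^2_x$, the compactness method \cite{Res} yields weak solutions for which \eqref{EE} is only known as an inequality. A strict inequality means that a positive amount of energy has reached infinite frequency. This is a much stronger event than a blow-up of $\nabla\theta$. The theory of SQG turbulence predicts such a cascade \cite{PHS}.

On the rigid side, commutator estimates in the style of \cite{CET} give conservation of the $L^2$ norm for SQG above the Onsager regularity $L^3_tC^{1/3}_x$, see \cite{Chae,Dai}. Anomalous dissipation was excluded in \cite{CTV} for long time averages of the damped critical equation, and in \cite{DRY} for the Hamiltonian $\||D|^{\beta/2-1}\theta\|_{L^2}^2$ under a compactness assumption. On the flexible side, convex integration gives SQG solutions that do not conserve the Hamiltonian \cite{BSV,BJN}, but these are far from bounded. Non-uniqueness for the forced equation is proved in \cite{MS}. Anomalous dissipation is known for passive scalars \cite{DEIJ}, and for the forced three-dimensional Navier--Stokes equations by Bru\`e and De Lellis \cite{BDL}, also at the Onsager regularity \cite{BCCDS}. In the latter two works the anomaly is carried by a passively advected component of the velocity. We are not aware of an example of anomalous dissipation of the $L^2$ norm for \eqref{QG} with a force in $L^1_tL^2_x$, even when $\LL=0$.

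\begin{definition}\label{def:VV}
Let $T_1>0$, $\theta_0\in L^2$ and $f\in L^1(0,T_1;L^2)$. A \emph{viscous approximation} is a family $(\theta^\nu,f^\nu)$, with $\nu\downarrow0$ possibly along a sequence, such that $\theta^\nu\in C([0,T_1];H^m)$ and $f^\nu\in L^\infty(0,T_1;H^m)$ for all $m$,
\begin{equation}\label{QGnu}
\partial_t\theta^\nu+u^\nu\cdot\nabla\theta^\nu+\LL\theta^\nu-\nu\Delta\theta^\nu=f^\nu,\qquad u^\nu=\nabla^\perp|D|^{\beta-2}\theta^\nu,
\end{equation}
and $\theta^\nu(0)\to\theta_0$ in $L^2$, $f^\nu\to f$ in $L^1(0,T_1;L^2)$. A \emph{vanishing viscosity solution} is a limit in $C([0,T_1];H^{-1})$ of a viscous approximation.
\end{definition}

Our first theorem shows that the energy equality can fail, by the full initial energy, for every supercritical diffusion.

\begin{theorem}\label{thm1}
Let $0<\beta\le1$ and $2\le p<\infty$. Suppose that
\begin{equation}\label{super}
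A(\xi)\le C\,\frac{(1+|\xi|)^\beta}{\log^\mu(e+|\xi|)}\qquad\text{for some }\mu>7p+1 .
\end{equation}
For every $\delta>0$ there exist $T\in(0,\delta)$, an integer $N\ge1$, and a force $f$ which is smooth for $t<T$, vanishes for $t\ge T$ and satisfies $\|f\|_{L^1_tL^p_x}\le\delta$, with the following properties.
\begin{enumerate}[\rm(i)]
\item Equation \eqref{QG} with $\theta_0=\cos(Nx_1)$ has a weak solution $\theta$ that is smooth for $t<T$ and belongs to $L^\infty_{t,x}\cap L^3_tC^s_x$ for all $0<s<\beta/3$. It satisfies
\[
\lim_{t\uparrow T}\|\theta(t)\|_{L^2}=\|\theta_0\|_{L^2},\qquad \theta(t)=0\quad\text{for }t\ge T .
\]
For $t\ge T$, the right side of \eqref{EE} exceeds the left side by $\frac12\|\theta_0\|_{L^2}^2$.
\item Every viscous approximation converges to $\theta$ in $C([0,T_1];H^{-1})$, for any $T_1$. Thus $\theta$ is the only vanishing viscosity solution.
\item For $T_1>T$ there is a viscous approximation, defined for all small $\nu$ and bounded in $L^\infty_{t,x}\cap L^3_tC^s_x$ for all $0<s<\beta/3$, such that $\theta^\nu(0)=\theta_0$, $f^\nu\to f$ in $L^1_tL^p_x$, and
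\[
\lim_{\nu\to0}\ \nu\int_0^{T_1}\|\nabla\theta^\nu\|_{L^2}^2\dd t=\frac12\|\theta_0\|_{L^2}^2 .
\]
\end{enumerate}
\end{theorem}

Condition \eqref{super} holds with every $\mu$ when $\LL=0$, or when $\LL=|D|^\alpha$ and $\alpha<\beta$. In the inviscid case the force can also be taken continuous in time.

\begin{theorem}\label{thm2}
Let $0<\beta\le1$ and $\LL=0$. There exist a smooth $\theta_0$, a force $f$ belonging to $C([0,\infty);L^p)$ for all $p<\infty$, a time $T_1$, and a viscous approximation defined for all small $\nu$, such that the following holds. The solutions $\theta^\nu$ start from $\theta_0$ and are bounded in $L^\infty_{t,x}$. For all finite $p,q\geq 1$, the forces $f^\nu$ are bounded in $L^\infty_tL^p_x$ and converge to $f$ in $L^q_tL^p_x$. Finally,
\[
\liminf_{\nu\to0}\ \nu\int_0^{T_1}\|\nabla\theta^\nu\|_{L^2}^2\dd t>0 .
\]
\end{theorem}

The last theorem shows that the range of $\alpha$ in Theorem \ref{thm1} is optimal. It needs no boundedness of the datum, the force or the solution.

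\begin{theorem}\label{thm3}
Let $0<\beta\le1$ and suppose that
\begin{equation}\label{crit}
A(\xi)\ge c\,\frac{|\xi|^\beta}{\log(e+|\xi|)}\qquad\text{for }|\xi|\ge1,
\end{equation}
with $c>0$. Let $\theta_0\in L^2$ and $f\in L^1(0,T_1;L^2)$. Then every viscous approximation satisfies $\nu\int_0^{T_1}\|\nabla\theta^\nu\|_{L^2}^2\dd t\to0$, and every vanishing viscosity solution satisfies \eqref{EE} for all $t\in[0,T_1]$.
\end{theorem}

Hence, for $\LL=|D|^\alpha$ and forces in $L^1_tL^2_x$, \emph{anomalous dissipation is possible exactly when $\alpha<\beta$}.

The main difficulty in Theorem \ref{thm1} is that the scalar is active. For SQG, a scalar of size one generates a velocity of size one. A small force can only generate a much smaller velocity, so a mixing flow cannot simply be imposed. We keep the scalar close to a single plane wave, for which the nonlinear term vanishes. The force erases the wave in thin parallel gaps. A weak sawtooth shear then tilts the wave by the same amount in each of the remaining strips, while the strips slide past each other. The sliding stops when each strip has moved by a whole number of wavelengths, and the force fills in the gaps. The result is again an exact plane wave, with a new wave vector, so the step can be repeated.

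Several ingredients have well-known precedents. Mixing by cutting and sliding goes back to constructions such as Depauw's \cite{Dep}. The smallness of the self-interaction of a wave packet, for an odd velocity law, is familiar from convex integration, where it is an obstacle \cite{IV,BSV}. Stopping the cascade at the viscous scale, with a force that depends on $\nu$, is taken from \cite{BDL}. The proof of Theorem \ref{thm3} combines the commutator identity of \cite{CET} with a splitting of the solution into a bounded part and a small part.

\begin{remark}[On the exponents]
For $\beta=1$, Theorem \ref{thm1} shows that the Onsager exponent $1/3$ for the $L^2$ norm is sharp for the forced equation. The restriction $\beta>0$ is natural, since there is no enstrophy anomaly for the Euler equation with $L^2$ vorticity \cite{LMN}. For the symbols \eqref{model} with $\alpha=\beta$ and forces in $L^1_tL^2_x$, the energy equality holds if $\mu\le1$ and can fail if $\mu>15$. We have not optimized the number $15$, and we do not decide the range in between.
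\end{remark}

\begin{remark}[On the force]
The force is essential to our construction, and it does not belong to $L^1_tL^\infty_x$. We do not settle whether the energy equality can fail with a smooth force, nor whether smooth solutions of the unforced supercritical equation blow up. Some force is needed for complete extinction: by \eqref{Ham} below, it requires $\|\theta_0\|_{H^{\beta/2-1}}\le\|f\|_{L^1_tL^2_x}$. This is why $N$ is large when $\delta$ is small. If smallness of $f$ is not required, the energy equality can fail from any smooth datum. Indeed, one joins the datum to $\cos(Nx_1)$ by a smooth path and defines $f$ along this path by \eqref{QG}.
\end{remark}

Section \ref{sec:prel} collects basic estimates. Section \ref{sec:thm1} contains the construction and the proofs of Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Section \ref{sec:thm3}.

We set $\gamma:=2-\beta\in[1,2)$ and $\{g,h\}:=\partial_1g\,\partial_2h-\partial_2g\,\partial_1h$, so that the nonlinear term is
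\[
\mathcal N(\theta):=u\cdot\nabla\theta=\{|D|^{-\gamma}\theta,\theta\}.
\]
For functions of zero mean, $\|g\|_{H^s}:=\||D|^sg\|_{L^2}$. Note that $\|u\|_{L^2}\le\|\theta\|_{L^2}$, since $\beta\le1$. We write $\|g\|_{\mathcal A}$ for the sum of the moduli of the Fourier coefficients of $g$, so that $\|g\|_{L^\infty}\le\|g\|_{\mathcal A}$. Constants $C$ may depend on $\beta$, $p$, $\mu$ and $K$, but never on the frequency parameters or on $\nu$.

\section{Preliminaries}\label{sec:prel}

\begin{lemma}\label{lem:L}
For $\lambda>0$ and $g\in C^2(\T^2)$,
\[
\|\LL g\|_{L^\infty}\le C\big(\|g\|_{L^\infty}+\lambda^{-2}\|\nabla^2g\|_{L^\infty}\big)\sup_{|\xi|\le\lambda}A(\xi).
\]
\end{lemma}

\begin{proof}
Since $K$ is even, we may replace the difference in \eqref{L} by $g(x)-\frac12g(x+y)-\frac12g(x-y)$. This is at most $C(\|g\|_{L^\infty}+\lambda^{-2}\|\nabla^2g\|_{L^\infty})\min\{1,\lambda^2|y|^2\}$ in modulus. The last factor is bounded by a constant times the average of $1-\cos(\xi\cdot y)$ over $|\xi|\le\lambda$. Now integrate against $K$.
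\end{proof}

Next consider the linear equation
\begin{equation}\label{lin}
\partial_tz+v\cdot\nabla z+\LL z-\nu\Delta z=g,\qquad \operatorname{div}v=0,\quad 0<\nu\le1,
\end{equation}
with $v$, $z(0)$ and $g$ as regular as in Definition \ref{def:VV}. It has a unique regular solution, which satisfies the energy identity
\begin{equation}\label{linEE}
\frac12\|z(t)\|_{L^2}^2+\int_0^t\big(\|z\|_A^2+\nu\|\nabla z\|_{L^2}^2\big)\dd s=\frac12\|z(0)\|_{L^2}^2+\int_0^t\langle g,z\rangle\dd s .
\end{equation}
This gives $\|z(t)\|_{L^2}\le\|z(0)\|_{L^2}+\int_0^t\|g\|_{L^2}\dd s$, and then
\begin{equation}\label{linE}
\|z(t)\|_{L^2}^2+2\int_0^t\big(\|z\|_A^2+\nu\|\nabla z\|_{L^2}^2\big)\dd s\le\big(\|z(0)\|_{L^2}+\|g\|_{L^1_tL^2_x}\big)^2 .
\end{equation}
As $K\ge0$, we also have the maximum principle (cf.\ \cite[Lemma 3.1]{XY})
\begin{equation}\label{MP}
\|z(t)\|_{L^\infty}\le\|z(0)\|_{L^\infty}+\|g\|_{L^1_tL^\infty_x}.
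\end{equation}
For the nonlinear equation \eqref{QGnu} we may test with $|D|^{-\gamma}\theta^\nu$. The nonlinear term drops out and both diffusion terms are nonnegative. Therefore
\begin{equation}\label{Ham}
\|\theta^\nu(t)\|_{H^{-\gamma/2}}\le\|\theta^\nu(t')\|_{H^{-\gamma/2}}+\int_{t'}^t\|f^\nu\|_{L^2}\dd s,\qquad t'\le t .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $z_m$ be a sequence of solutions of \eqref{lin} on $[0,T_1]$ with zero mean. Suppose that the drifts $v_m$ are bounded in $L^\infty_tL^2_x$, that $z_m(0)$ converges in $L^2$, and that $g_m$ converges in $L^1_tL^2_x$. Then $(z_m)$ is relatively compact in $C([0,T_1];H^{-1})$. If \eqref{crit} holds, it is also relatively compact in $L^2_{t,x}$.
\end{lemma}

\begin{proof}
By \eqref{linE}, $z_m$ is bounded in $L^\infty_tL^2_x$. Since $A(\xi)\le C(1+|\xi|^2)$, the functions $\partial_tz_m-g_m$ are bounded in $L^\infty_tH^{-3}_x$. The first claim follows from the Arzel\`a--Ascoli theorem and interpolation. The second follows from \eqref{linE} and the inequality
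\[
\|z\|_{L^2}^2\le R^2\|z\|_{H^{-1}}^2+\Big(\inf_{|\xi|\ge R}A(\xi)\Big)^{-1}\|z\|_A^2,\qquad R\ge1.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:thm1}

\subsection{An auxiliary lemma}

The following lemma changes one coordinate of the wave vector of a plane wave. It takes a time only slightly longer than the turnover time $\lambda^{-\beta}$, and it uses a force with small time integral.

\begin{lemma}\label{lem:step}
Let $\lambda$ and $\epsilon\le\frac14$ be integer powers of $2$, and put
\begin{equation}\label{par}
k:=\epsilon^5\lambda,\qquad \tau:=k^{-\beta}\epsilon^{-2}=\lambda^{-\beta}\epsilon^{-2-5\beta}.
\end{equation}
Assume $k\ge1$. Let $\xi,\xi'\in(\lambda\Z)^2$ satisfy $|\xi|,|\xi'|\le3\lambda$ and $\xi_i=\xi_i'\ne0$ for some $i\in\{1,2\}$. Then there is a smooth function $\theta$ on $\T^2\times[0,\tau]$, equal to $\cos(\xi\cdot x)$ near $t=0$ and to $\cos(\xi'\cdot x)$ near $t=\tau$, such that for all $t$:
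\begin{enumerate}[\rm(a)]
\item the Fourier support of $\theta(t)$ lies in $(k\Z)^2\setminus\{0\}$;
\item $\big|\,\|\theta(t)\|_{L^2}-\sqrt2\,\pi\big|\le C\epsilon$, and $\|\nabla^l\theta(t)\|_{L^\infty}\le C\lambda^l$ for $l=0,1,2$;
\item $\|\partial_t\theta+\mathcal N(\theta)\|_{L^p}\le C\epsilon^{1/p}\tau^{-1}$ for $2\le p<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\mathcal N$ commutes with the rotation by $\pi/2$. So we may assume that $\xi_2=\xi_2'$, and then $\lambda\le|\xi_2|\le3\lambda$. Since $k$ divides $\lambda$, the number $q:=(\xi_1'-\xi_1)/k$ is an integer, and $|q|\le6\lambda/k$.

\medskip
\textbf{Step 1:} the wave.

Fix smooth functions $\sigma_1,\sigma_2:[0,1]\to[0,1]$. The first vanishes near $0$ and $1$ and equals $1$ on $[\frac14,\frac34]$. The second equals $0$ on $[0,\frac13]$ and $1$ on $[\frac23,1]$. Let $\chi:\R\to[0,1]$ be smooth and $2\pi$-periodic, equal to $1$ within distance $\epsilon$ of $\pi+2\pi\Z$ and to $0$ beyond distance $2\epsilon$, with $|\chi^{(m)}|\le C_m\epsilon^{-m}$. Set
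\[
a(y,t):=1-\sigma_1(t/\tau)\chi(y),\qquad \omega(t):=q\,\sigma_2(t/\tau).
\]
Let $W(\cdot,t)$ be the $2\pi$-periodic function that equals $a(y,t)e^{i\omega(t)y}$ for $|y|\le\pi$. This function is smooth in $(y,t)$. Indeed, $a$ vanishes near $y=\pm\pi$ when $t/\tau\in(\frac14,\frac34)$, and $\omega$ is a locally constant integer when $t/\tau\notin[\frac13,\frac23]$. Define
\[
w(x,t):=\operatorname{Re}\big(W(kx_1,t)e^{i\xi\cdot x}\big).
\]
Then $w=\cos(\xi\cdot x)$ near $t=0$ and $w=\cos(\xi'\cdot x)$ near $t=\tau$. Since $k|\omega|+k/\epsilon\le7\lambda$,
\begin{equation}\label{wb}
\|\nabla^lw\|_{L^\infty}\le C\lambda^l\quad(l=0,1,2),\qquad \|w\|_{L^2}^2=\frac12\int_{\T^2}a(kx_1,t)^2\dd x=2\pi^2+O(\epsilon).
\end{equation}

Take the $2\pi$-periodic sawtooth that equals $y$ on $(-\pi,\pi)$, and let $S$ be its convolution with a standard even mollifier supported in $[-\epsilon,\epsilon]$. Then $S$ is odd, $S(y)=y$ for $|y|\le\pi-\epsilon$, and
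\begin{equation}\label{Shat}
|\widehat S(j)|\le C|j|^{-1}(1+\epsilon|j|)^{-6},\qquad j\ne0 .
\end{equation}
When $\dot\omega\ne0$, the function $a$ vanishes for $\pi-\epsilon\le|y|\le\pi$. Hence $\partial_tW=\partial_ta\,e^{i\omega y}+i\dot\omega SW$ for $|y|\le\pi$. In terms of $w$, this reads
\begin{equation}\label{wtr}
\partial_tw+v\,\partial_2w=F,\qquad v(x_1,t):=-\frac{\dot\omega(t)}{\xi_2}S(kx_1),\qquad |F|\le\frac C\tau\,\chi(kx_1).
\end{equation}
In particular,
\begin{equation}\label{F}
\|F\|_{L^p}\le C\epsilon^{1/p}\tau^{-1}.
\end{equation}

\medskip
\textbf{Step 2:} the shear and the error terms.

Inside the strips, the wave vector of $w$ is $\zeta(t):=\xi+k\omega(t)e_1$. It lies on the segment from $\xi$ to $\xi'$, so $r(t):=|\zeta(t)|$ satisfies $\lambda\le r\le3\lambda$ and $|\dot r|\le C\lambda/\tau$. Define the functions $\Psi(x_1,t)$ and $B(x_1,t)$, of zero mean, by
\[
\partial_1\Psi=v+r^{-\gamma}|D|^\gamma v,\qquad B=|D|^\gamma\Psi .
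\]
The second term in $\partial_1\Psi$ will compensate for the transport of $B$ by the velocity of the wave. We put
\[
\theta:=B+w,\qquad E:=\big(|D|^{-\gamma}-r^{-\gamma}\big)w .
\]
Since $B=0$ near $t=0$ and near $t=\tau$, the function $\theta$ has the required initial and final values. Property (a) is clear.

We have $|D|^{-\gamma}\theta=\Psi+r^{-\gamma}w+E$. As $\{\Psi,B\}=\{w,w\}=0$,
\[
\mathcal N(\theta)=\big(\partial_1\Psi-r^{-\gamma}\partial_1B\big)\partial_2w-\partial_1B\,\partial_2E+\{E,w\}.
\]
By definition, $\partial_1\Psi-r^{-\gamma}\partial_1B=v-r^{-2\gamma}|D|^{2\gamma}v$. Together with \eqref{wtr}, this gives the identity
\begin{equation}\label{err}
\partial_t\theta+\mathcal N(\theta)=F+\partial_tB-\big(r^{-2\gamma}|D|^{2\gamma}v\big)\partial_2w-\partial_1B\,\partial_2E+\{E,w\}.
\end{equation}

\medskip
\textbf{Step 3:} the estimates for the shear.

We have $|\dot\omega|+\tau|\ddot\omega|\le C\lambda/(k\tau)$. Thus \eqref{Shat} yields, for $0\le s\le5$,
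\begin{equation}\label{vb}
\||D|^sv\|_{\mathcal A}+\tau\||D|^s\partial_tv\|_{\mathcal A}\le\frac{C}{k\tau}\,k^s\epsilon^{-\max\{s,1\}} .
\end{equation}
By \eqref{par},
\begin{equation}\label{id}
\frac1{k\tau}=k^{1-\gamma}\epsilon^2,\qquad \lambda^{-\gamma}\Big(\frac k\epsilon\Big)^\gamma=\epsilon^{4\gamma}\le\epsilon^4 .
\end{equation}
Now $\partial_1B=|D|^\gamma v+r^{-\gamma}|D|^{2\gamma}v$. Using \eqref{vb} with $s=\gamma-1$ and $s=2\gamma-1$, and the bounds for $r$ and $\dot r$, we get
\begin{equation}\label{B0}
\|B\|_{\mathcal A}+\tau\|\partial_tB\|_{\mathcal A}\le\frac C{k\tau}\,k^{\gamma-1}\big(\epsilon^{-1}+\epsilon^{5\gamma}\epsilon^{1-2\gamma}\big)\le C\epsilon .
\end{equation}
In the same way, for $l=1,2$,
\begin{equation}\label{B1}
\|\partial_1^lB\|_{\mathcal A}\le\frac C{k\tau}\Big(\frac k\epsilon\Big)^{\gamma+l-1}=Ck^l\epsilon^{3-\gamma-l}\le C\lambda^l .
\end{equation}
Property (b) follows from \eqref{wb}, \eqref{B0} and \eqref{B1}. For the third term on the right of \eqref{err}, we obtain from \eqref{vb} and \eqref{id} that
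\begin{equation}\label{e3}
\big\|\big(r^{-2\gamma}|D|^{2\gamma}v\big)\partial_2w\big\|_{L^\infty}\le\frac C{k\tau}\,\epsilon^8\lambda=\frac{C\epsilon^3}\tau .
\end{equation}

\medskip
\textbf{Step 4:} the estimates for the wave.

The Fourier coefficients of $W$ are
\[
c_j=\frac1{2\pi}\int_{-\pi}^\pi a(y,t)e^{i(\omega-j)y}\dd y .
\]
Integration by parts produces no boundary terms, because either $\omega$ is an integer or $a$ vanishes near $\pm\pi$. Also $\int_{-\pi}^\pi|\partial_y^ma|\dd y\le C_m\epsilon^{1-m}$ for $m\ge1$. Hence
\[
|c_j|\le C\min\big\{1,\ |j-\omega|^{-1},\ \epsilon^{-3}|j-\omega|^{-4}\big\},
\]
and so
\begin{equation}\label{cj}
\sum_j|c_j|\le C\log\frac1\epsilon,\qquad \sum_j|j-\omega|^s|c_j|\le C\epsilon^{-s}\quad(s=1,2).
\end{equation}
Put $\zeta_j:=\xi+jke_1=\zeta+(j-\omega)ke_1$ and $m_j:=|\zeta_j|^{-\gamma}-|\zeta|^{-\gamma}$. Then
\[
w=\operatorname{Re}\sum_jc_je^{i\zeta_j\cdot x},\qquad E=\operatorname{Re}\sum_jm_jc_je^{i\zeta_j\cdot x}.
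\]
The segment from $\zeta$ to $\zeta_j$ stays at distance at least $|\xi_2|\ge\lambda$ from the origin. Therefore
\[
|m_j|\le C\lambda^{-\gamma-1}k|j-\omega| .
\]
By \eqref{cj}, $\|\partial_2E\|_{L^\infty}\le C\lambda^{-\gamma}k/\epsilon$. With \eqref{B1} and \eqref{id}, this gives
\begin{equation}\label{e4}
\|\partial_1B\,\partial_2E\|_{L^\infty}\le\frac C{k\tau}\Big(\frac k\epsilon\Big)^\gamma\lambda^{-\gamma}\frac k\epsilon\le\frac{C\epsilon^3}\tau .
\end{equation}

The last term in \eqref{err} has a second cancellation, since the vectors $\zeta_j$ are almost parallel:
\[
|\zeta_j^\perp\cdot\zeta_{j'}|=|\xi_2|\,k\,|j-j'|\le3\lambda k\big(|j-\omega|+|j'-\omega|\big).
\]
Consequently, by \eqref{cj},
\[
\|\{E,w\}\|_{L^\infty}\le\sum_{j,j'}|m_j|\,|c_j|\,|c_{j'}|\,|\zeta_j^\perp\cdot\zeta_{j'}|\le C\lambda^{-\gamma}k^2\epsilon^{-2}\log\frac1\epsilon .
\]
We have $\lambda^{-\gamma}k^2=k^\beta\epsilon^{5\gamma}=\epsilon^{5\gamma-2}/\tau$ and $\gamma\ge1$. Thus
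\begin{equation}\label{e5}
\|\{E,w\}\|_{L^\infty}\le\frac{C\epsilon}\tau\log\frac1\epsilon\le\frac{C\epsilon^{1/2}}\tau .
\end{equation}
Inserting \eqref{F}, \eqref{B0}, \eqref{e3}, \eqref{e4} and \eqref{e5} into \eqref{err} proves (c).
\end{proof}

\subsection{The cascade}\label{subsec:cascade}

Let $\lambda_n:=2^n$. Put $\xi^n:=\lambda_ne_1$ for even $n$, and $\xi^n:=\lambda_ne_2$ for odd $n$. Suppose that we are given powers of two $\epsilon_n\to0$ for which the numbers $k_n,\tau_n$ defined by \eqref{par} satisfy
\begin{equation}\label{adm}
k_n\to\infty,\qquad\sum_n\tau_n<\infty .
\end{equation}
Let $n_0$ be even and so large that $\epsilon_n\le\frac14$ and $k_n\ge1$ for $n\ge n_0$. Set
\[
t_{n_0}:=0,\qquad t_{n+1}:=t_n+2\tau_n,\qquad T:=\lim_{n\to\infty}t_n .
\]
On $[t_n,t_{n+1}]$ we apply Lemma \ref{lem:step} twice, with $(\lambda,\epsilon)=(\lambda_n,\epsilon_n)$, along the wave vectors
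\[
\xi^n\ \longrightarrow\ \xi^n+\xi^{n+1}\ \longrightarrow\ \xi^{n+1}.
\]
These vectors lie in $(\lambda_n\Z)^2$ and have length at most $\sqrt5\,\lambda_n$. Each step keeps a nonzero coordinate fixed, so the lemma applies. The pieces join to a smooth function $\theta$ on $\T^2\times[0,T)$ with $\theta(t_n)=\cos(\xi^n\cdot x)$. In particular $\theta(0)=\cos(Nx_1)$ with $N=2^{n_0}$. Define
\[
f:=\partial_t\theta+\mathcal N(\theta)+\LL\theta\quad\text{for }t<T,\qquad \theta:=0,\ \ f:=0\quad\text{for }t\ge T .
\]

By Lemma \ref{lem:step}(a) and (b), $\theta$ is bounded, and
\begin{equation}\label{lim}
\|\theta(t)\|_{L^2}\to\sqrt2\,\pi=\|\theta(0)\|_{L^2},\qquad\|\theta(t)\|_{H^{-\gamma/2}}\to0\qquad\text{as }t\uparrow T .
\end{equation}
By Lemma \ref{lem:step}(b), (c) and Lemma \ref{lem:L}, for $t\in[t_n,t_{n+1}]$ we have
\begin{equation}\label{fb}
\|\LL\theta(t)\|_{L^\infty}\le C\sup_{|\xi|\le\lambda_n}A(\xi),\qquad
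\|f(t)\|_{L^p}\le C\epsilon_n^{1/p}\tau_n^{-1}+C\sup_{|\xi|\le\lambda_n}A(\xi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}(i)]
Fix $\rho$ with $p<\rho<(\mu-1)/7$. Let $\epsilon_n$ be the largest power of two not exceeding $n^{-\rho}$. Then
\begin{equation}\label{taun}
\tau_n\le\lambda_n^{-\beta}\epsilon_n^{-7}\le C\lambda_n^{-\beta}n^{7\rho},
\end{equation}
and \eqref{adm} holds. By \eqref{super}, $\sup_{|\xi|\le\lambda_n}A(\xi)\le C\lambda_n^\beta n^{-\mu}$. Hence \eqref{fb} gives
\[
\int_0^T\big(\|f\|_{L^p}+\|\LL\theta\|_{L^\infty}\big)\dd t\le C\sum_{n\ge n_0}\big(n^{-\rho/p}+n^{7\rho-\mu}\big).
\]
The series converges. If $n_0$ is large, then $\|f\|_{L^1_tL^p_x}\le\delta$ and $T<\delta$. It also follows that $\int_0^T\|\theta\|_A^2\dd t<\infty$.

By Lemma \ref{lem:step}(b) and interpolation, $\|\theta(t)\|_{C^s}\le C\lambda_n^s$ on $[t_n,t_{n+1}]$ for $0<s<1$. Therefore
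\[
\int_0^T\|\theta\|_{C^s}^3\dd t\le C\sum_n\lambda_n^{3s-\beta}n^{7\rho}<\infty\qquad\text{if }s<\beta/3 .
\]

We have $u\theta\in L^\infty_tL^1_x$, and $\theta(t)\to0$ in distributions as $t\uparrow T$. So $\theta$ is a weak solution of \eqref{QG} on $(0,\infty)$. The equality \eqref{EE} holds for $t<T$, where $\theta$ is smooth. Letting $t\uparrow T$ and using \eqref{lim}, we find
\[
\int_0^T\|\theta\|_A^2\dd t=\int_0^T\langle f,\theta\rangle\dd t .
\]
For $t\ge T$, the two sides of \eqref{EE} thus differ by $\frac12\|\theta_0\|_{L^2}^2=\pi^2$.
\end{proof}

\subsection{The vanishing viscosity limit}

\begin{proof}[Proof of Theorem \ref{thm1}(ii)]
Let $(\theta^\nu,f^\nu)$ be any viscous approximation. For $t<T$, the difference $z=\theta^\nu-\theta$ solves
\[
\partial_tz+u^\nu\cdot\nabla z+\LL z-\nu\Delta z=-(u^\nu-u)\cdot\nabla\theta+f^\nu-f+\nu\Delta\theta .
\]
Since $\|u^\nu-u\|_{L^2}\le\|z\|_{L^2}$, the energy identity and Gr\"onwall's inequality give $\theta^\nu\to\theta$ in $C([0,t'];L^2)$ for every $t'<T$ with $t'\le T_1$. This is enough if $T_1<T$.

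Otherwise, we apply \eqref{Ham} from the time $t_n$:
\[
\limsup_{\nu\to0}\ \sup_{t_n\le t\le T_1}\|\theta^\nu(t)\|_{H^{-\gamma/2}}\le\|\theta(t_n)\|_{H^{-\gamma/2}}+\int_{t_n}^T\|f\|_{L^2}\dd t .
\]
As $n\to\infty$, the right side tends to zero, and so does $\sup_{t\ge t_n}\|\theta(t)\|_{H^{-\gamma/2}}$. Hence $\theta^\nu\to\theta$ in $C([0,T_1];H^{-\gamma/2})$, and therefore in $C([0,T_1];H^{-1})$.
\end{proof}

For the remaining statements we stop the cascade at a time $t_m$, where $m=m(\nu)$. Put $\Gamma:=\nu\lambda_m^2+A(\xi^m)$ and
\begin{equation}\label{stop}
(\theta^\nu,f^\nu):=
\begin{cases}
\big(\theta,\ f-\nu\Delta\theta\big),&0\le t<t_m,\\[2pt]
\big(e^{-\Gamma(t-t_m)}\cos(\xi^m\cdot x),\ 0\big),&t\ge t_m .
\end{cases}
\end{equation}
The operator $\mathcal N$ vanishes on plane waves. So this pair solves \eqref{QGnu}, with the regularity required in Definition \ref{def:VV}. The functions $\theta^\nu$ are uniformly bounded, and for $T_1>T$,
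\begin{equation}\label{diss}
\nu\int_{t_m}^{T_1}\|\nabla\theta^\nu\|_{L^2}^2\dd t=\pi^2\,\frac{\nu\lambda_m^2}\Gamma\Big(1-e^{-2\Gamma(T_1-t_m)}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}(iii)]
The numbers $\nu_m:=\lambda_m^{\beta-2}m^{-7\rho-1}$ decrease to zero, and $\nu_m\le C\nu_{m+1}$. For small $\nu$, choose $m$ with $\nu_{m+1}<\nu\le\nu_m$. By Lemma \ref{lem:step}(b) and \eqref{taun},
\[
\nu\int_0^{t_m}\big(\|\Delta\theta\|_{L^\infty}+\|\nabla\theta\|_{L^2}^2\big)\dd t\le C\nu_m\sum_{n<m}\lambda_n^{2-\beta}n^{7\rho}\le\frac Cm .
\]
Since also $\int_{t_m}^T\|f\|_{L^p}\dd t\to0$, we get $f^\nu\to f$ in $L^1_tL^p_x$. Moreover, the viscous dissipation before $t_m$ tends to zero. Next,
\[
\nu\lambda_m^2\approx\lambda_m^\beta m^{-7\rho-1}\to\infty,\qquad\frac{A(\xi^m)}{\nu\lambda_m^2}\le Cm^{7\rho+1-\mu}\to0 .
\]
So \eqref{diss} tends to $\pi^2=\frac12\|\theta_0\|_{L^2}^2$. Finally,
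\[
\int_{t_m}^{T_1}\|\theta^\nu\|_{C^s}^3\dd t\le\frac{C\lambda_m^{3s}}\Gamma\le C\lambda_m^{3s-\beta}m^{7\rho+1},
\]
which is bounded for $s<\beta/3$. On $[0,t_m]$ the same norm is bounded by part (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We run the cascade more slowly. Let $\epsilon_n$ be the smallest power of two for which $\tau_n=\lambda_n^{-\beta}\epsilon_n^{-2-5\beta}\le n^{-2}$. Then
\[
\tau_n\approx n^{-2},\qquad\epsilon_n\approx\big(n^2\lambda_n^{-\beta}\big)^{\frac1{2+5\beta}},\qquad k_n\ge\lambda_n^{\frac2{2+5\beta}} .
\]
Thus $\epsilon_n$ decays exponentially and \eqref{adm} holds. As $A=0$, \eqref{fb} gives
\[
\sup_{t_n\le t\le t_{n+1}}\|f(t)\|_{L^p}\le Cn^2\epsilon_n^{1/p}\to0\qquad\text{for every }p\in[2,\infty).
\]
Hence $f\in C([0,\infty);L^p)$ for all finite $p$.

Let $T_1=T+1$, and use \eqref{stop} with $m$ determined by $1<\nu\lambda_m^2\le4$. On $[t_n,t_{n+1}]$ with $n<m$, we have $\|\nu\Delta\theta\|_{L^\infty}\le C4^{n-m}$. So $f^\nu$ is bounded in $L^\infty_tL^p_x$, and $f^\nu(t)\to f(t)$ in $L^p$ for every $t$. By dominated convergence, $f^\nu\to f$ in $L^q_tL^p_x$ for finite $q$. By \eqref{diss}, the viscous dissipation is at least $\pi^2(1-e^{-2})$.
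\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec:thm3}

\subsection{An auxiliary lemma}

We first prove the energy equality for bounded solutions of the linear equation whose drift is generated by a scalar in the energy class.

\begin{lemma}\label{lem:flux}
Assume \eqref{crit}. Let $\theta\in L^\infty_tL^2_x$ and $h\in L^\infty_{t,x}\cap C([0,T_1];H^{-1})$ have zero mean and satisfy $\int_0^{T_1}(\|\theta\|_A^2+\|h\|_A^2)\dd t<\infty$. Let $u=\nabla^\perp|D|^{-\gamma}\theta$, and suppose that
\[
\partial_th+\operatorname{div}(uh)+\LL h=g
\]
in distributions, with $g$ smooth. Then for all $t\in[0,T_1]$,
\begin{equation}\label{hEE}
\frac12\|h(t)\|_{L^2}^2+\int_0^t\|h\|_A^2\dd s=\frac12\|h(0)\|_{L^2}^2+\int_0^t\langle g,h\rangle\dd s .
\end{equation}
\end{lemma}

\begin{proof}
Let a subscript $j\ge1$ denote convolution with a standard mollifier $\varphi_j$ supported in $\{|y|\le2^{-j}\}$. Testing the mollified equation with $h_j$ gives
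\begin{equation}\label{hj}
\frac12\|h_j(t)\|_{L^2}^2+\int_0^t\|h_j\|_A^2\dd s=\frac12\|h_j(0)\|_{L^2}^2+\int_0^t\big(\langle g_j,h_j\rangle+\Pi_j\big)\dd s,
\end{equation}
where
\[
\Pi_j:=\int_{\T^2}\big((uh)_j-u_jh_j\big)\cdot\nabla h_j\dd x .
\]
Write $\delta_yz:=z(\cdot-y)-z$ and $\Omega_j(z):=\sup_{|y|\le2^{-j}}\|\delta_yz\|_{L^2}$. The identity of \cite{CET},
\[
(uh)_j-u_jh_j=\int\varphi_j(y)\,\delta_yu\,\delta_yh\dd y-(u-u_j)(h-h_j),
\]
shows that
\[
|\Pi_j|\le C2^j\|h\|_{L^\infty}\,\Omega_j(u)\,\Omega_j(h).
\]

By Plancherel's theorem, $\Omega_j(z)^2\le C\sum_\xi\min\{1,4^{-j}|\xi|^2\}|\widehat z(\xi)|^2$. For $0<s<2$ and $|\xi|\ge1$, summing the two geometric ranges gives
\[
\sum_{j\ge1}\frac{2^{js}}j\min\{1,4^{-j}|\xi|^2\}\le\frac{C_s|\xi|^s}{\log(e+|\xi|)} .
\]
We apply this with $s=\beta$ to $h$, and with $s=2-\beta$ to $u$. Since $|\widehat u(\xi)|=|\xi|^{\beta-1}|\widehat\theta(\xi)|$, assumption \eqref{crit} yields
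\[
\sum_{j\ge1}\frac{2^{j\beta}}j\,\Omega_j(h)^2\le C\|h\|_A^2,\qquad\sum_{j\ge1}\frac{2^{j(2-\beta)}}j\,\Omega_j(u)^2\le C\|\theta\|_A^2 .
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{j\ge1}\frac1j\int_0^{T_1}|\Pi_j|\dd t\le C\|h\|_{L^\infty_{t,x}}\int_0^{T_1}\|\theta\|_A\|h\|_A\dd t<\infty .
\]
The harmonic series diverges, so $\int_0^{T_1}|\Pi_j|\dd t\to0$ along a subsequence. Passing to the limit in \eqref{hj} along this subsequence proves \eqref{hEE}.
\end{proof}

\subsection{Passage to the limit}

Let $(\theta^\nu,f^\nu)$ be a viscous approximation. By \eqref{linE} and Lemma \ref{lem:comp}, every sequence $\nu\to0$ has a subsequence along which $\theta^\nu$ converges to some $\theta$ in $C([0,T_1];H^{-1})\cap L^2_{t,x}$. Along it, $u^\nu\to u=\nabla^\perp|D|^{-\gamma}\theta$ in $L^2_{t,x}$, and $\int_0^{T_1}\|\theta\|_A^2\dd t<\infty$ by lower semicontinuity. Fix such a subsequence and a time $t\in[0,T_1]$. We claim that
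\begin{equation}\label{claim}
R^\nu:=\|\theta^\nu(t)-\theta(t)\|_{L^2}^2+\int_0^t\big(\|\theta^\nu-\theta\|_A^2+\nu\|\nabla\theta^\nu\|_{L^2}^2\big)\dd s\longrightarrow0 .
\end{equation}
Taking $t=T_1$ then shows that the viscous dissipation vanishes. Passing to the limit in the energy identity \eqref{linEE} for $\theta^\nu$ gives \eqref{EE}. So \eqref{claim} implies the theorem. To prove it, we may assume that $R^\nu$ converges, and we may pass to further subsequences.

\medskip
\textbf{Step 1:} splitting off a bounded part.

Let $\eta>0$. Choose smooth $g_0$ and $g$, of zero mean, with
\[
\|\theta_0-g_0\|_{L^2}+\|f-g\|_{L^1_tL^2_x}\le\eta .
\]
Let $h^\nu$ solve the linear equation \eqref{lin} with drift $u^\nu$, force $g$ and datum $g_0$. By \eqref{MP}, $h^\nu$ is bounded in $L^\infty_{t,x}$ uniformly in $\nu$. The remainder $z^\nu:=\theta^\nu-h^\nu$ solves the same linear equation with force $f^\nu-g$ and datum $\theta^\nu(0)-g_0$. Hence \eqref{linE} gives
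\begin{equation}\label{zsmall}
\limsup_{\nu\to0}\Big(\|z^\nu(t)\|_{L^2}^2+\int_0^t\big(\|z^\nu\|_A^2+\nu\|\nabla z^\nu\|_{L^2}^2\big)\dd s\Big)\le\eta^2 .
\end{equation}

\medskip
\textbf{Step 2:} strong convergence of the bounded part.

By Lemma \ref{lem:comp}, we may assume that $h^\nu\to h$ in $C([0,T_1];H^{-1})\cap L^2_{t,x}$. Since $u^\nu\to u$ in $L^2_{t,x}$, the limit $h$ satisfies the hypotheses of Lemma \ref{lem:flux}, and hence \eqref{hEE}. The right side of the identity \eqref{linEE} for $h^\nu$ converges to the right side of \eqref{hEE}. Therefore
\[
\frac12\|h^\nu(t)\|_{L^2}^2+\int_0^t\big(\|h^\nu\|_A^2+\nu\|\nabla h^\nu\|_{L^2}^2\big)\dd s\longrightarrow\frac12\|h(t)\|_{L^2}^2+\int_0^t\|h\|_A^2\dd s .
\]
The terms $\|h^\nu(t)\|_{L^2}^2$ and $\int_0^t\|h^\nu\|_A^2\dd s$ are weakly lower semicontinuous, and the viscous term is nonnegative. So the first two terms converge separately, and the viscous term tends to zero. Weak convergence together with convergence of the norms now gives
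\begin{equation}\label{hstrong}
\|h^\nu(t)-h(t)\|_{L^2}^2+\int_0^t\big(\|h^\nu-h\|_A^2+\nu\|\nabla h^\nu\|_{L^2}^2\big)\dd s\longrightarrow0 .
\end{equation}

\medskip
\textbf{Step 3:} conclusion.

By \eqref{zsmall} and lower semicontinuity, the limit $z=\theta-h$ satisfies
\[
\|z(t)\|_{L^2}^2+\int_0^t\|z\|_A^2\dd s\le\eta^2 .
\]
We write $\theta^\nu-\theta=(h^\nu-h)+z^\nu-z$ and $\nabla\theta^\nu=\nabla h^\nu+\nabla z^\nu$. Then \eqref{zsmall} and \eqref{hstrong} give $\lim R^\nu\le6\eta^2$. Since $\eta$ is arbitrary, \eqref{claim} follows, and Theorem \ref{thm3} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, Onsager critical solutions of the forced Navier--Stokes equations. Commun. Pure Appl. Anal. 23 (2024).

\bibitem{BDL} E. Bru\`e and C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations. Comm. Math. Phys. 400 (2023).

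\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen, Flexibility for the SQG equation with an $L^{4/3+}$ active scalar. arXiv:2608.16641.

\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, Nonuniqueness of weak solutions to the SQG equation. Comm. Pure Appl. Math. 72 (2019).

\bibitem{CV} L. Caffarelli and A. Vasseur, Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation. Ann. of Math. 171 (2010).

\bibitem{Chae} D. Chae, On the conserved quantities for the weak solutions of the Euler equations and the quasi-geostrophic equations. Comm. Math. Phys. 266 (2006).

\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation. Comm. Math. Phys. 165 (1994).

\bibitem{CIW} P. Constantin, G. Iyer and J. Wu, Global regularity for a modified critical dissipative quasi-geostrophic equation. Indiana Univ. Math. J. 57 (2008).

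\bibitem{CTV} P. Constantin, A. Tarfulea and V. Vicol, Absence of anomalous dissipation of energy in forced two dimensional fluid equations. Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{CW} P. Constantin and J. Wu, Regularity of H\"older continuous solutions of the supercritical quasi-geostrophic equation. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem{DKSV} M. Dabkowski, A. Kiselev, L. Silvestre and V. Vicol, Global well-posedness of slightly supercritical active scalar equations. Anal. PDE 7 (2014).

\bibitem{Dai} M. Dai, Regularity criterion and energy conservation for the supercritical quasi-geostrophic equation. arXiv:1505.02293.

\bibitem{Dep} N. Depauw, Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. C. R. Math. Acad. Sci. Paris 337 (2003).

\bibitem{DRY} L. De Rosa and U. K. Yuzbasioglu, Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit. arXiv:2604.19732.

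\bibitem{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer and I.-J. Jeong, Anomalous dissipation in passive scalar transport. Arch. Ration. Mech. Anal. 243 (2022).

\bibitem{IV} P. Isett and V. Vicol, H\"older continuous solutions of active scalar equations. Ann. PDE 1 (2015).

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg, Global well-posedness for the critical 2D dissipative quasi-geostrophic equation. Invent. Math. 167 (2007).

\bibitem{LMN} M. C. Lopes Filho, A. L. Mazzucato and H. J. Nussenzveig Lopes, Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence. Arch. Ration. Mech. Anal. 179 (2006).

\bibitem{MS} F. Mengual and M. Solera, Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations. arXiv:2601.00331.

\bibitem{PHS} R. T. Pierrehumbert, I. M. Held and K. L. Swanson, Spectra of local and nonlocal two-dimensional turbulence. Chaos Solitons Fractals 4 (1994).

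\bibitem{Res} S. G. Resnick, Dynamical problems in non-linear advective partial differential equations. Ph.D. thesis, University of Chicago, 1995.

\bibitem{Sil} L. Silvestre, On the differentiability of the solution to an equation with drift and fractional diffusion. Indiana Univ. Math. J. 61 (2012).

\bibitem{SVZ} L. Silvestre, V. Vicol and A. Zlato\v{s}, On the loss of continuity for super-critical drift-diffusion equations. Arch. Ration. Mech. Anal. 207 (2013).

\bibitem{XY} L. Xue and Z. Ye, On the differentiability issue of the drift-diffusion equation with nonlocal L\'evy-type diffusion. arXiv preprint, January 2016; Pacific J. Math. 293 (2018).

\end{thebibliography}

\end{document}
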